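\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rk}{Remark}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}

\begin{document}

\title{$C^1$ stability of endomorphisms on manifolds of any dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a self map of a closed manifold is $C^1$ structurally stable if and only if it has no critical points and satisfies the Axiom A and the Strong Transversality Condition. This was conjectured by Iglesias, Portela and Rovella, who obtained the necessity in general and the sufficiency in dimension two. For maps without critical points, stability is also shown to be equivalent to infinitesimal stability. As an application, every self covering is $C^0$ approximated by $C^1$ stable maps, which answers two questions of the same authors.
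\end{abstract}

\maketitle

\section{Introduction}
The $C^1$ structurally stable diffeomorphisms of a closed manifold were determined by J.~Robbin \cite{robbin}, C.~Robinson \cite{rob} and R.~Ma\~n\'e \cite{ma}: they are the Axiom A diffeomorphisms whose stable and unstable manifolds meet transversally. Among noninvertible maps, the expanding ones are stable (M.~Shub \cite{sh}), but hyperbolicity together with this kind of transversality is no longer enough (F.~Przytycki \cite{prz1,prz}). A point has many pasts, each past carries its own unstable manifold, and a conjugacy has to respect the way in which all of them cross.

Throughout, $M$ is a closed connected Riemannian manifold of dimension $m\geq1$, and $d_0$ is the $C^0$ distance between self maps of $M$. A map $f\in C^1(M,M)$ is {\em $C^1$ stable} if for every $g$ in a $C^1$ neighborhood of $f$ there is a homeomorphism $h$ of $M$ with $hf=gh$. It is {\em infinitesimally stable} if every continuous vector field along $f$ equals $v\circ f-Df(v)$ for some continuous vector field $v$ on $M$. The Axiom A is understood in its strong form.

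\begin{defi}
A map $f$ satisfies the Axiom A if its nonwandering set is hyperbolic and equals the closure of the set of periodic points, and $f$ is injective on each basic piece that is not expanding.
\end{defi}

J.~Iglesias, A.~Portela and A.~Rovella \cite{ipr} introduced a {\em Strong Transversality Condition} for endomorphisms. It asks that the stable manifold of a point and all the unstable manifolds through that point be in general position (see Definition \ref{stc}). Building on \cite{prz} and on the work of N.~Aoki, K.~Moriyasu and N.~Sumi \cite{ams}, they showed that a $C^1$ stable map has no critical points and satisfies the Axiom A and this condition. They proved the converse for $m=2$ and conjectured it for every $m$; see also the survey \cite{ber}. Their proof relies on the fact that, on a surface, unstable manifolds can cross only in the basins of periodic attractors.

In higher dimensions, stable maps without saddle pieces were constructed in \cite{ipr2}. The closest general result is due to P.~Berger and A.~Kocsard \cite{bk}, following \cite{br}. Under weaker hypotheses they obtain a conjugacy between inverse limits, which need not descend to $M$. Here the conjecture is proved, in the following stronger form.

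\begin{thm}\label{main}
In every dimension, the following conditions on a map $f\in C^1(M,M)$ are equivalent:
\begin{enumerate}
\item $f$ is $C^1$ stable.
\item $f$ has no critical points and satisfies the Axiom A and the Strong Transversality Condition.
\item $f$ has no critical points and satisfies the Strong Transversality Condition.
\item $f$ has no critical points and is infinitesimally stable.
\item There is $C>0$ such that, for every $g$ in a $C^1$ neighborhood of $f$, there is a homeomorphism $h$ with $hf=gh$ and $d_0(h,\mathrm{id})\leq C\,d_0(f,g)$.
\end{enumerate}
\end{thm}

The implication $(1)\Rightarrow(2)$ is quoted from \cite{ipr}, and $(2)\Rightarrow(1)$ is the conjecture. For diffeomorphisms, the characterizations (3), (4) and (5) go back to J.~Franks \cite{fr} and Ma\~n\'e \cite{ma1,ma2}. For endomorphisms, H.~Ikeda \cite{ik} obtained $\Omega$-stability for the maps in the interior of the set of infinitesimally stable maps.

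The proof gives a criterion that is easy to check in examples. We use it to extend to endomorphisms the isotopy and density theorems of S.~Smale \cite{sm2} and Shub \cite{sh2}.

\begin{thm}\label{dense}
Let $f\in C^1(M,M)$ have no critical points and let $\epsilon>0$. There is a smooth $C^1$ stable map $g$ with $d_0(f,g)<\epsilon$, which is joined to $f$ by a path of maps without critical points.
\end{thm}

This settles both questions at the end of \cite{ipr}. A homotopy class contains a stable map exactly when it contains a map without critical points, and the two torus carries a noninvertible stable map that is not semiconjugate to an expanding map (Section \ref{more}).

No invariant foliations are constructed. In Section \ref{nec}, transversality is turned into an inequality for finitely supported covector fields. In Section \ref{suf}, this inequality is used to solve the linearized conjugacy equation on finite trees of preimages. However large the tree is, the homogeneous equation has an $m$-dimensional space of solutions, and so the solutions can be chosen linearly with uniform bounds. Averaging them gives an approximate right inverse defined by a finite sum with smooth coefficients. This form of the inverse is what forces the resulting semiconjugacy to be injective.

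Several ideas are borrowed. The passage to covectors is that of Ma\~n\'e \cite{ma2}, and Lemma \ref{quasi} is a branched version of a compactness argument of R.~Sacker and G.~Sell \cite{ss}. The use of a right inverse of the linearized equation comes from J.~Moser \cite{mo} and Robbin \cite{robbin}. Comparing whole orbits to obtain injectivity is also Robbin's idea, and smoothing to treat the $C^1$ case is Robinson's \cite{rob}. Finite time solutions are glued by a partition of unity and then averaged in recent work of S.~Tikhomirov \cite{ti}, who obtains in this way semiconjugacies for diffeomorphisms of Banach spaces.

\section{Definitions}\label{defs}
A {\em covering} will mean a $C^1$ self map of $M$ without critical points. In this section $f$ is a covering.

{\bf Notation:} The number of sheets of $f$ is $b$, and $\kappa\geq1$ is a bound for all the norms $\|Df_x\|$ and $\|Df_x^{-1}\|$. A {\em preorbit} of $z$ is a sequence $\bar z=\{z_n\}_{n\geq0}$ with $z_0=z$ and $f(z_{n+1})=z_n$.

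We will often use that the fibers of a fixed iterate $f^n$ are {\em uniformly separated}: the distance between two different points with the same image is bounded away from zero.

\medskip
\noindent{\em Stable and unstable spaces.} For a point $z$ and a preorbit $\bar z$ of $z$, put
\begin{align*}
E^s(z)&=\{u\in T_zM:\ |Df^n_z(u)|\to0\},\\
E^u(\bar z)&=\{u\in T_zM:\ |(Df^n_{z_n})^{-1}(u)|\to0\}.
\end{align*}
An indexed family of subspaces of $T_zM$ is in {\em general position} if the sum of their annihilators in $T_z^*M$ is direct. Equivalently, their codimensions add up to the codimension of their intersection.

\begin{defi}\label{stc}
A covering satisfies the Strong Transversality Condition if, for every $z\in M$, the family formed by $E^s(z)$ and the spaces $E^u(\bar z)$, indexed by the preorbits $\bar z$ of $z$, is in general position.
\end{defi}

\begin{rk}\label{same}
The definition makes sense without the Axiom A. When the Axiom A holds, it is the condition of \cite{ipr}. Indeed, in that case $E^s(z)$ is the tangent space of the stable manifold of $z$, every preorbit $\bar z$ converges to a basic piece, and $E^u(\bar z)$ is the tangent space of the corresponding branch of unstable manifold (see \cite{prz1,prz}). Preorbits converging to an expanding piece have $E^u(\bar z)=T_zM$ and impose nothing.

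The wording of \cite[Definition 3]{ipr} mentions only the preorbits coming from saddle pieces. The preorbit that a point of an attractor has inside that attractor must be counted too, as it is in \cite[Remark 1]{ipr}. Counting it amounts to asking that the unstable sets of saddle pieces miss the attractors, which is necessary for stability by \cite[Theorem C]{prz}.
\end{rk}

We will work with the dual spaces
\begin{align*}
F^s(z)&=\{\xi\in T^*_zM:\ \sup\nolimits_n|\xi\circ(Df^n_z)^{-1}|<\infty\},\\
F^u(\bar z)&=\{\xi\in T^*_zM:\ \sup\nolimits_n|\xi\circ Df^n_{z_n}|<\infty\}.
\end{align*}

\begin{lemma}\label{direct}
Under the Strong Transversality Condition, the sum of $F^s(z)$ and all the spaces $F^u(\bar z)$ is direct, for every $z$. In particular, at most $m$ preorbits of $z$ have $F^u(\bar z)\neq0$.
\end{lemma}
\begin{proof}
The inequality $|\xi(u)|\leq|\xi\circ(Df_z^n)^{-1}|\,|Df_z^n(u)|$ shows that $F^s(z)$ annihilates $E^s(z)$. In the same way, $F^u(\bar z)$ annihilates $E^u(\bar z)$.
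\end{proof}

\noindent{\em The linearized operators.} Vector fields carry the supremum norm. A {\em covector field} will always mean a section $\eta$ of $T^*M$ that vanishes outside a finite set, with the norm $\|\eta\|=\sum_x|\eta(x)|$. A single covector is regarded as a covector field. Put $\langle\eta,v\rangle=\sum_x\eta(x)(v(x))$ and
$$
Tv(x)=Df_x^{-1}\big(v(f(x))\big),\qquad
P\eta(z)=\sum_{f(x)=z}\eta(x)\circ Df_x^{-1}.
$$
Both operators have norm at most $\kappa$, and $\langle P\eta,v\rangle=\langle\eta,Tv\rangle$. We write $P_f$ when the map has to be specified; note that $P_{fg}=P_fP_g$. A covering is infinitesimally stable exactly when $I-T$ maps the space of continuous vector fields onto itself.

\begin{defi}
A covering satisfies Condition {\rm (L)} if there is $\beta>0$ such that $\|\eta\|\leq\beta\|\eta-P\eta\|$ for every covector field $\eta$.
\end{defi}

This condition will be verified by means of the next observation.

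\begin{lemma}\label{convex}
If $\ell\geq1$ and a covector field $\eta$ satisfies
\begin{equation}\label{conv}
4\|P^\ell\eta\|\leq\|\eta\|+\|P^{2\ell}\eta\|,
\end{equation}
then $\|\eta\|\leq3\ell\kappa^{2\ell}\|\eta-P\eta\|$.
\end{lemma}
\begin{proof}
Let $\delta=\|\eta-P\eta\|$. Then $\|\eta-P^k\eta\|\leq k\kappa^k\delta$ for all $k$, so (\ref{conv}) gives $4\|\eta\|-4\ell\kappa^\ell\delta\leq2\|\eta\|+2\ell\kappa^{2\ell}\delta$.
\end{proof}

\section{Necessary conditions}\label{nec}
By \cite[Theorem 1]{ipr} and Remark \ref{same}, a $C^1$ stable map of $M$ has no critical points and satisfies the Axiom A and the Strong Transversality Condition. This result is used only for the implication $(1)\Rightarrow(2)$. We now show that Condition (L) is necessary for each of the conditions (3) and (4) of Theorem \ref{main}.

\begin{prop}\label{pL}
A covering that is infinitesimally stable, or that satisfies the Strong Transversality Condition, satisfies Condition {\rm (L)}.
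\end{prop}

\noindent{\em Proof in the infinitesimally stable case.}
By the open mapping theorem there is $\beta$ such that every continuous vector field $w$ equals $v-Tv$ for some $v$ with $\|v\|\leq\beta\|w\|$. Given $\eta$, take a continuous $w$ with $\|w\|\leq1$ and $\langle\eta,w\rangle=\|\eta\|$. Then $\|\eta\|=\langle\eta-P\eta,v\rangle\leq\beta\|\eta-P\eta\|$. \qed

\medskip
In the rest of the section $f$ is a covering that satisfies the Strong Transversality Condition. The Axiom A is not assumed.

\subsection{Controlling a bounded number of orbits.}

\begin{lemma}\label{quasi}
For each $q\geq1$ there are $C>0$ and $\lambda\in(0,1)$ such that, if $\eta$ is supported on at most $q$ points and $0\leq k\leq n$, then
$$
\|P^k\eta\|\leq C\lambda^{\min\{k,\,n-k\}}\big(\|\eta\|+\|P^n\eta\|\big).
$$
\end{lemma}
\begin{proof}
We claim that there is $N\geq1$ such that every $\eta$ supported on at most $q$ points satisfies
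\begin{equation}\label{window}
2\|P^N\eta\|\leq\max_{0\leq j\leq2N}\|P^j\eta\|.
\end{equation}
Suppose not. Then for each $N$ there is such a field $\eta_N$ with $\|P^N\eta_N\|=1$ and $\|P^j\eta_N\|<2$ for $0\leq j\leq2N$. List its support as $y_N^1,\dots,y_N^q$, with repetitions if needed. For $|k|\leq N$ consider the points $f^{N+k}(y^i_N)$, the values of $P^{N+k}\eta_N$ at these points, and the partition of $\{1,\dots,q\}$ that records which of these points coincide.

Pass to a subsequence of values of $N$ along which, for every $k\in\Z$, the points and the covectors converge and the partition is eventually equal to a fixed partition $\mathcal P_k$. In the limit, each block $c\in\mathcal P_k$ has a point $x_k(c)$ and a covector $\xi_k(c)$ at that point. Different blocks may have the same point. The following properties hold:
\begin{enumerate}
\item[(a)] $|\xi_k(c)|\leq2$ for all $k$ and $c$, and $\sum_{c\in\mathcal P_0}|\xi_0(c)|=1$.
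\item[(b)] Each $c\in\mathcal P_{k+1}$ is a union of blocks $c'$ of $\mathcal P_k$. The points $x_k(c')$ of these blocks are pairwise different preimages of $x_{k+1}(c)$, and $\xi_{k+1}(c)=\sum_{c'\subset c}P\xi_k(c')$.
\end{enumerate}
The points in (b) are different because the fibers of $f$ are uniformly separated.

The partitions become coarser as $k$ grows, so there is $K>0$ such that $\mathcal P_k$ is constant for $k\leq-K$ and constant for $k\geq K$. By (a) and (b), some $c_1\in\mathcal P_{-K}$ has $\xi_{-K}(c_1)\neq0$. Let $c\in\mathcal P_K$ contain $c_1$, let $c_1,\dots,c_r$ be the blocks of $\mathcal P_{-K}$ contained in $c$, and put $z=x_K(c)$. Following the blocks that contain $c_i$, from time $K$ down to $-\infty$, gives a preorbit $\bar z^i$ of $z$. These $r$ preorbits are pairwise different, since by (b) any two of them differ at the last time before their blocks merge. Moreover
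$$
\xi_K(c)=\sum_{i=1}^rP^{2K}\xi_{-K}(c_i).
$$
No blocks merge before time $-K$ or after time $K$. Hence (a) shows that the left side lies in $F^s(z)$ and that the $i$-th summand lies in $F^u(\bar z^i)$. The first summand is not zero, which contradicts Lemma \ref{direct}. This proves (\ref{window}).

Now let $a_j=\|P^j\eta\|$. Each $P^j\eta$ is supported on at most $q$ points, so $2a_j\leq\max_{|i-j|\leq N}a_i$ for all $j\geq N$. Let $a=\max_{0\leq j\leq n+N}a_j$. If $a>0$, this maximum is not attained in $[N,n]$, and therefore $a\leq\kappa^N(a_0+a_n)$. By induction on $i$ we get $a_k\leq2^{-i}a$ whenever $iN\leq k\leq n-iN$. Take $C=2\kappa^N$ and $\lambda=2^{-1/N}$.
\end{proof}

\subsection{The expanding part.}
The fibers of $f^n$ have $b^n$ points, so Lemma \ref{quasi} does not apply to them directly. The next two lemmas show that, outside a region where $f$ expands, only $m$ points of a fiber remain. Let
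$$
R=\{z\in M:\ \sup\nolimits_n\|(Df_z^n)^{-1}\|<\infty\}.
$$
This set may be empty. Clearly $f^{-1}(R)=R$.

\begin{lemma}\label{rep}
Let $C$ and $\lambda$ be given by Lemma \ref{quasi} for $q=1$. Then $\|(Df^k_z)^{-1}\|\leq C\lambda^k$ for all $z\in R$ and $k\geq0$, and $R$ is compact. If $F^u(\bar z)=0$, then every accumulation point of the preorbit $\bar z$ belongs to $R$.
\end{lemma}
\begin{proof}
If $\xi$ is a covector at $z\in R$, then $a_n=\|P^n\xi\|$ is bounded. Since $a_k\leq C\lambda^k(a_0+a_{2k})$, it tends to zero. Letting $n\to\infty$ in Lemma \ref{quasi} gives $a_k\leq C\lambda^ka_0$. This proves the estimate, which describes $R$ by closed conditions.

Assume that $F^u(\bar z)=0$. We claim that for all large $n$,
\begin{equation}\label{back}
|\xi|\leq|\xi\circ Df^n_{z_n}|\quad\text{for every }\xi\in T^*_zM.
\end{equation}
Otherwise, for infinitely many $n$ there is a unit covector $\xi_n$ with $|\xi_n\circ Df^n_{z_n}|<1$. Lemma \ref{quasi}, applied to $\xi_n\circ Df^n_{z_n}$, gives $|\xi_n\circ Df^k_{z_k}|\leq2C$ for $k\leq n$. A limit of the $\xi_n$ is then a nonzero element of $F^u(\bar z)$, a contradiction.

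By (\ref{back}), $\|P^n\eta\|\leq\|\eta\|$ for every covector $\eta$ at $z_n$, if $n$ is large. Lemma \ref{quasi} now gives $\|(Df^k_{z_n})^{-1}\|\leq2C$ for $k\leq n$. At an accumulation point of $\bar z$ this bound holds for every $k$.
\end{proof}

\begin{lemma}\label{thin}
For each $\ell\geq1$ there are a set $Y\subset M$ and a summable sequence $\{c_j\}_{j\geq0}$ of positive numbers such that:
\begin{enumerate}
\item Every fiber of $f^{2\ell}$ has at most $m$ points in $Y$.
\item $\|(Df_x^j)^{-1}\|\leq c_j$ whenever $f^j(x)\notin Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{rep} there are $k\geq1$ and $\delta>0$ such that $\|(Df_x^k)^{-1}\|\leq1/2$ on the open $\delta$-neighborhood $U_0$ of $R$ (which is empty if $R$ is). Then $f^{-k}(U_0)\subset U_0$. Indeed, if $f^k(y)\in U_0$, take a path of length less than $\delta$ from $R$ to $f^k(y)$ and lift it by $f^k$ to a path that ends at $y$. The lift starts in $R$, and an initial segment contained in $U_0$ has length less than $\delta/2$. So the lift never leaves $U_0$. It follows that $U=\bigcap_{j=0}^{k-1}f^{-j}(U_0)$ is an open neighborhood of $R$ with $f^{-1}(U)\subset U$.

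The compact sets $Y_n=f^n(M\setminus U)$ decrease. Let $X$ be their intersection. If $z\in X$, the finite sets $f^{-1}(z)\cap Y_n$ are nonempty and decrease, so $z$ has a preimage in $X$. Consequently, different points of $f^{-2\ell}(z)\cap X$ lie on different preorbits of $z$ contained in $X$. A preorbit contained in $X$ avoids $U$, so it has $F^u\neq0$ by Lemma \ref{rep}. By Lemma \ref{direct}, every fiber of $f^{2\ell}$ has at most $m$ points in $X$.

The same is true for $Y_n$ if $n$ is large. Otherwise each $Y_n$ would contain $m+1$ points of some fiber, and by uniform separation these would accumulate on $m+1$ different points of a fiber in $X$. Fix such an $n$ and put $Y=Y_n$.

If $j\geq n$ and $f^j(x)\notin Y$, then $f^{j-n}(x)\in U$. So all the points $x,\dots,f^{j-n}(x)$ lie in $U\subset U_0$, and (2) holds with $c_j=\kappa^{n+k}2^{-\lfloor(j-n)/k\rfloor}$. For $j<n$ take $c_j=\kappa^j$.
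\end{proof}

\noindent{\em End of the proof of Proposition \ref{pL}.}
Apply Lemma \ref{quasi} with $q=m$ and choose $\ell\geq1$ with $C\lambda^\ell\leq1/4$. Then (\ref{conv}) holds for all fields supported on at most $m$ points. Take $Y$ from Lemma \ref{thin}. The three norms in (\ref{conv}) are additive when a field is decomposed along the fibers of $f^{2\ell}$. Hence (\ref{conv}) holds for every covector field supported in $Y$.

Let $\eta$ be any covector field and put $\zeta=\eta-P\eta$. Let $Q$ be multiplication by the characteristic function of $M\setminus Y$, so that $\|QP^j\|\leq c_j$. Apply $Q$ to the identity $\eta=\sum_{j<n}P^j\zeta+P^n\eta$ and let $n\to\infty$. This gives $\|Q\eta\|\leq c\|\zeta\|$, where $c=\sum c_j$. The field $\eta'=\eta-Q\eta$ is supported in $Y$, and
$$
\|\eta'-P\eta'\|\leq\|\zeta\|+(1+\kappa)\|Q\eta\|\leq\big(1+(1+\kappa)c\big)\|\zeta\|.
$$
By Lemma \ref{convex}, Condition (L) holds with $\beta=c+3\ell\kappa^{2\ell}(1+(1+\kappa)c)$. \qed

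\section{Examples}\label{ex}
In \cite{sm2,sh2} a diffeomorphism is made stable by fitting it to a handle decomposition. In the same spirit, we compose a generic covering with a long time map of a gradient flow. This section is not needed for Theorem \ref{main}.

\begin{prop}\label{pex}
Given a covering $f$ and $\epsilon>0$, there is a smooth covering $g$ that satisfies Condition {\rm (L)}, has $d_0(f,g)<\epsilon$, and is joined to $f$ by a path of coverings.
\end{prop}

A {\em Morse--Smale gradient flow} is the gradient flow of a smooth Morse function, for some metric, whose stable and unstable manifolds meet transversally. The stable manifolds form a finite partition of $M$ into submanifolds, and so do the unstable ones. Those through $x$ are denoted by $W^s(x)$ and $W^u(x)$. Two classical results will be used:
\begin{enumerate}
\item[(S)] Every smooth gradient field is $C^0$ approximated by generators of Morse--Smale gradient flows (\cite{sm1} and the density of Morse functions).
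\item[(MT)] Let $M^{(b)}$ be the set of $b$-tuples of different points of $M$, and let $Z$ be a submanifold of $M^{(b)}\times M^b$. For a residual set of $f\in C^\infty(M,M)$, the map $(y_i)_i\mapsto((y_i)_i,(f(y_i))_i)$ is transverse to $Z$ (multijet transversality, \cite[Chapter II, Theorem 4.13]{gg}).
\end{enumerate}

\begin{lemma}\label{small}
For every $\epsilon>0$ there is a Morse--Smale gradient flow $\varphi_t$ such that $d_0(\varphi_t,\mathrm{id})<\epsilon$ for all $t\geq0$.
\end{lemma}
\begin{proof}
Cover $M$ by the interiors of finitely many closed balls $B_i$, with radii smaller than $\epsilon/2$ and than the injectivity radius. Let $r_i$ be the distance to the center of $B_i$ minus its radius. By Sard's theorem, after a small change of the radii, the functions $r_i$ that vanish at any given point have independent differentials there.

Each point then has a chart in which these $r_i$ are among the coordinates and whose closure misses the other spheres $\partial B_j$. Take finitely many such charts and glue their Euclidean inner products on $T^*M$ by a partition of unity. For the resulting metric and a small $a>0$, the covectors $dr_i$ and $dr_j$ ($i\neq j$) are orthogonal wherever $|r_i|\leq a$ and $|r_j|\leq a$.

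Let $\chi:\R\to\R$ be smooth, with $\chi'$ supported in $(-a,a)$ and $\chi'(0)>0$, and put $\psi=\sum_i\chi\circ r_i$. On $\partial B_i$ one has $dr_i(\nabla\psi)=\chi'(0)|dr_i|^2>0$. Thus $-\nabla\psi$ points strictly into each $B_i$. By (S), the same holds for the generator of some Morse--Smale gradient flow. Each $B_i$ is forward invariant under this flow.
\end{proof}

\noindent{\em Proof of Proposition \ref{pex}.}
Take the flow of Lemma \ref{small} for $\epsilon/2$, and let $\varphi$ be its time one map.

{\bf (1) A generic covering.} For singularities $p_1,\dots,p_b,p$ of the flow, consider
$$
Z=\{(y_1,\dots,y_b,z,\dots,z)\in M^{(b)}\times M^b:\ y_i\in W^u(p_i),\ z\in W^s(p)\}.
$$
By (MT), after an arbitrarily $C^1$ small perturbation, we may assume that $f$ is smooth and that transversality holds for these finitely many submanifolds. This has the following consequence.
\begin{itemize}
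\item[$(*)$] Let $\zeta$ be supported on $f^{-1}(z)=\{y_1,\dots,y_b\}$. If each $\zeta(y_i)$ annihilates $T_{y_i}W^u(y_i)$ and $P_f\zeta$ annihilates $T_zW^s(z)$, then $\zeta=0$.
\end{itemize}
Indeed, the covector $\big((-\zeta(y_i))_i,(\zeta(y_i)\circ Df_{y_i}^{-1})_i\big)$ annihilates both the tangent space of the corresponding $Z$ and the image of the differential of the map in (MT).

{\bf (2) An inequality for long times.} We claim that if $n$ is large, then every covector field $\zeta$ satisfies
\begin{equation}\label{long}
4\kappa\|\zeta\|\leq\|P_\varphi^{-n}\zeta\|+\|P_\varphi^nP_f\zeta\|.
\end{equation}
The three norms are additive along the fibers of $f$. So if the claim fails, then for infinitely many $n$ there is a field $\zeta_n$ of norm one, supported on a fiber of $f$, for which the right side is less than $4\kappa$.

The diffeomorphism $\varphi$ satisfies the Strong Transversality Condition. Apply Lemma \ref{quasi} to $\varphi$, with $q=1$, at each point of the supports of $P_\varphi^{-n}\zeta_n$ and $P_f\zeta_n$. It gives
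$$
\|P_\varphi^{-k}\zeta_n\|\leq5\kappa C,\qquad\|P_\varphi^kP_f\zeta_n\|\leq5\kappa C\qquad(0\leq k\leq n).
$$
A subsequence of the $\zeta_n$ converges to a field $\zeta$ of norm one, supported on a fiber $f^{-1}(z)$, which satisfies these bounds for all $k\geq0$. As in Lemma \ref{direct}, each $\zeta(y)$ annihilates $T_yW^u(y)$ and $P_f\zeta$ annihilates $T_zW^s(z)$. This contradicts $(*)$.

{\bf (3) The map $g$.} Let $g=\varphi^nf$, with $n$ as in (\ref{long}). Taking $\zeta=P_g\eta=P_\varphi^nP_f\eta$, we obtain
$$
4\kappa\|P_g\eta\|\leq\|P_f\eta\|+\|P_g^2\eta\|\leq\kappa\big(\|\eta\|+\|P_g^2\eta\|\big)
$$
for every $\eta$. By Lemma \ref{convex}, applied to $g$ with $\ell=1$, the map $g$ satisfies Condition (L). The coverings $\varphi_tf$, $0\leq t\leq n$, join $f$ to $g$ and stay $\epsilon/2$-close to $f$. \qed

\section{Sufficient conditions}\label{suf}
In this section $f$ is a covering that satisfies Condition (L) with constant $\beta$. We prove:

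\begin{prop}\label{psuf}
The map $f$ satisfies conditions {\rm (4)} and {\rm (5)} of Theorem \ref{main}.
\end{prop}

\subsection{Finite trees of preimages.}

\begin{lemma}\label{nonper}
For each $k\geq1$ the set of fixed points of $f^k$ has empty interior.
\end{lemma}
\begin{proof}
Otherwise take the least $k$ for which the interior is not empty. The fixed point sets of the lower iterates are closed and nowhere dense, so this interior contains a point $z$ of least period $k$. There $Df^k_z$ is the identity. If $\xi\neq0$ is a covector at $z$, then $\eta=\sum_{j=0}^{k-1}P^j\xi$ is not zero and $P\eta=\eta$. This contradicts (L).
\end{proof}

Fix $N\geq1$. For $z\in M$, let $V_z$ be the space of families of vectors $u(y,j)\in T_yM$, indexed by the pairs with $0\leq j\leq N$ and $y\in f^{-j}(z)$. Define $W_z$ in the same way with $1\leq j\leq N$. Both spaces carry the maximum norm. Define $L_z:V_z\to W_z$ by
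$$
(L_zu)(y,j)=u(y,j)-Df_y^{-1}\big(u(f(y),j-1)\big).
$$
The local inverse branches of the iterates of $f$ make $V$ and $W$ continuous vector bundles over $M$ with continuous norms, and $L$ is a continuous bundle map.

\begin{lemma}\label{tree}
There is a continuous family of linear maps $G_z:W_z\to V_z$ such that $L_zG_z=I$ and $\|G_z\|\leq\beta_1$, where $\beta_1=(m+1)\beta+1$ does not depend on $N$.
\end{lemma}
\begin{proof}
Suppose first that $f^k(z)\neq z$ for $1\leq k\leq N$. Then the sets $f^{-j}(z)$, $0\leq j\leq N$, are pairwise disjoint. The duals $V_z^*$ and $W_z^*$ are isometrically identified with spaces of covector fields, and the adjoint of $L_z$ is $I-P$. Let $w\in W_z$. By (L), the functional $\eta-P\eta\mapsto\langle\eta,w\rangle$ is well defined on $(I-P)W_z^*\subset V_z^*$ and has norm at most $\beta\|w\|$. A Hahn--Banach extension of it is an element $u\in V_z$ with $L_zu=w$ and $\|u\|\leq\beta\|w\|$.

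An element of $\ker L_z$ is determined by its component $u(z,0)$, which is arbitrary. So $\ker L_z$ has dimension $m$. By Auerbach's lemma it has a basis of unit vectors whose coordinate functionals have norm one. Extending these functionals to $V_z$ gives a projection $\pi$ onto $\ker L_z$ with $\|\pi\|\leq m$. Put $G_zw=u-\pi u$. This does not depend on the solution $u$ of $L_zu=w$, so $G_z$ is a linear right inverse of $L_z$, and $\|G_z\|\leq(m+1)\beta$.

The points considered so far are dense by Lemma \ref{nonper}. Taking limits, every $L_z$ has a right inverse of norm at most $(m+1)\beta$. Given $z_0$, extend such a right inverse at $z_0$ to a continuous family $G'_z$ of linear maps. Near $z_0$, the maps $G'_z(L_zG'_z)^{-1}$ form a continuous family of right inverses of norm at most $\beta_1$. The right inverses of $L_z$ with this bound form a convex set, so the local families can be glued by a partition of unity.
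\end{proof}

\subsection{Construction of an approximate right inverse.}
To prove injectivity we will need the inverse on a space of pairs of points, as well as on $M$. The next definition covers both cases.

\begin{defi}
An extension of $f$ is a set $S$ with maps $\sigma:S\to S$ and $p:S\to M$ such that $p\sigma=fp$, and $p$ maps $\sigma^{-1}(s)$ bijectively onto $f^{-1}(p(s))$ for every $s\in S$.
\end{defi}

By induction, $p$ maps $\sigma^{-j}(s)$ bijectively onto $f^{-j}(p(s))$ for every $j$. A {\em field on $S$} is a bounded function $w$ with $w(s)\in T_{p(s)}M$. Fields carry the supremum norm, and $T$ acts on them by $Tw(s)=Df_{p(s)}^{-1}(w(\sigma(s)))$.

\begin{lemma}\label{inverse}
There are $N\geq1$, $K\geq1$ and linear maps $A_{kj}(x,y):T_yM\to T_xM$, depending smoothly on $(x,y)\in M\times M$, with the following property. On every extension of $f$, the operator
\begin{equation}\label{J}
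Jw(s)=\sum_{k=0}^{N-1}\ \sum_{j=1}^N\ \sum_{t:\ \sigma^j(t)=\sigma^k(s)}A_{kj}(p(s),p(t))\,w(t)
\end{equation}
satisfies $\|J\|\leq K$ and $\|(I-T)J-I\|\leq1/4$.
\end{lemma}
\begin{proof}
Take $N\geq16\beta_1$ and the maps $G_z$ of Lemma \ref{tree}. Let $w$ be a field on an extension $S$. For $r\in S$, define $w_r\in W_{p(r)}$ by $w_r(p(t),j)=w(t)$ for $t\in\sigma^{-j}(r)$, and put $u_r=G_{p(r)}w_r$. For $0\leq k\leq N$ define a field $a_k$ on $S$ by
$$
a_k(s)=u_{\sigma^k(s)}(p(s),k).
$$
Then $\|a_k\|\leq\beta_1\|w\|$. For $1\leq k\leq N$ and $r=\sigma^k(s)$, the component $(p(s),k)$ of the equation $L_{p(r)}u_r=w_r$ reads $a_k(s)-Ta_{k-1}(s)=w(s)$. Therefore $J_0w=\frac1N\sum_{k=0}^{N-1}a_k$ satisfies
$$
(I-T)J_0w=w+\frac{a_0-a_N}{N},
$$
and $\|(I-T)J_0-I\|\leq1/8$.

The operator $J_0$ has the form (\ref{J}). Its coefficient $A^0_{kj}(x,y)$ is defined when $f^k(x)=f^j(y)$. If $z$ is this common point, the coefficient is $1/N$ times the block of $G_z$ that takes the component $(y,j)$ to the component $(x,k)$. It does not depend on the extension, and it is continuous on the compact set $\{f^k(x)=f^j(y)\}\subset M\times M$.

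The sum (\ref{J}) has at most $\nu=N^2b^N$ terms. Extend each $A^0_{kj}$ continuously to $M\times M$, and approximate it within $1/(8(1+\kappa)\nu)$ by a smooth $A_{kj}$. Then $\|(I-T)(J-J_0)\|\leq1/8$ and $\|J\|\leq\beta_1+1$ on every extension.
\end{proof}

The map $f$ is an extension of itself, with $p=\mathrm{id}$. In this case $J$ preserves continuous vector fields, because the solutions $y$ of $f^j(y)=f^k(x)$ are given locally by $b^j$ continuous functions of $x$. So $(I-T)J$ is invertible on the space of continuous vector fields, and $I-T$ is onto. This proves condition (4).

\subsection{Construction of the conjugacy.}
From now on $J$ and $K$ are fixed. For $g$ close to $f$ and small $u\in T_xM$, put
$$
\Phi^g_x(u)=u-Df_x^{-1}\Big(\exp_{f(x)}^{-1}\big(g(\exp_xu)\big)\Big).
$$
The map $\Phi^f_x$ and its differential vanish at $u=0$. By compactness, there are $r_0>0$, smaller than the injectivity radius, and a $C^1$ neighborhood $\mathcal U$ of $f$ with this property: for all $g\in\mathcal U$ and $x\in M$, the map $\Phi^g_x$ is defined on the ball $|u|\leq r_0$ and has Lipschitz constant at most $1/(8K)$ there. We may assume that every $g\in\mathcal U$ is a covering with $b$ sheets.

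Let $g\in\mathcal U$ and $\delta=d_0(f,g)$, so that $|\Phi^g_x(0)|\leq\kappa\delta$. Shrinking $\mathcal U$, we may take $\delta$ as small as needed; in particular $4\kappa K\delta\leq r_0$. For a vector field $v$, write $\Phi^g(v)$ for the field $x\mapsto\Phi^g_x(v(x))$. On the ball $\|w\|\leq2\kappa\delta$ in the space of continuous vector fields, the map
$$
w\mapsto w-(I-T)Jw+\Phi^g(Jw)
$$
has Lipschitz constant at most $1/4+1/8<1/2$, and its value at $0$ has norm at most $\kappa\delta$. So it is a contraction of this ball into itself. Let $w$ be its fixed point, and put
$$
v=Jw,\qquad h(x)=\exp_xv(x).
$$
Then $(I-T)v=\Phi^g(v)$, that is, $v(f(x))=\exp_{f(x)}^{-1}(g(h(x)))$. Hence $h$ is continuous and
\begin{equation}\label{semi}
hf=gh,\qquad\|w\|\leq2\kappa\delta,\qquad d_0(h,\mathrm{id})=\|v\|\leq2\kappa K\delta.
\end{equation}

\subsection{Injectivity of $h$.}

\begin{lemma}\label{inj}
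There is $\delta_0>0$, independent of $g\in\mathcal U$, such that $h$ is injective if $\delta<\delta_0$.
\end{lemma}
\begin{proof}
Let
$$
S=\{(x,x')\in M\times M:\ h(x)=h(x')\},\qquad\rho=\max_{(x,x')\in S}d(x,x').
$$
By (\ref{semi}), $\rho\leq4\kappa K\delta$ and $\sigma=f\times f$ maps $S$ into itself. We must show that $\rho=0$. The constants $c_1,\dots,c_4$ below depend only on $M$, $f$ and $J$.

{\bf (1) $S$ is an extension of $f$ for each of its two projections.} If $\delta$ is small, then $h$ is injective on each fiber of $f$, by uniform separation. It maps $f^{-1}(x)$ into $g^{-1}(h(x))$, and both sets have $b$ points, so it is a bijection between them. Therefore, if $(x,x')\in S$, for each $y\in f^{-1}(x)$ there is exactly one $y'\in f^{-1}(x')$ with $(y,y')\in S$, and conversely. This proves the assertion.

Fields on $S$ will refer to the first projection. For $s=(x,x')\in S$, let $\Pi_s:T_{x'}M\to T_xM$ be the parallel transport along the short geodesic. Define
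$$
e(s)=\exp_x^{-1}(x'),\qquad\Delta u(s)=\Pi_su(x')-u(x),
$$
where $u$ is any continuous vector field on $M$. Note that $\|e\|=\rho$.

{\bf (2) The field $e$ almost solves the homogeneous equation.} Since $e(\sigma(s))=\exp_{f(x)}^{-1}(f(\exp_xe(s)))$, one has $(I-T)e(s)=\Phi^f_x(e(s))$. Hence
\begin{equation}\label{e1}
\|(I-T)e\|\leq\frac{\rho}{8K}.
\end{equation}

{\bf (3) The field $e$ is almost in the image of $J$.} For $x'$ and $z$ near $x$, consider the vector
$$
\Theta(x,x',z)=\exp_x^{-1}(x')+\Pi_{(x,x')}\exp_{x'}^{-1}(z)-\exp_x^{-1}(z)\in T_xM.
$$
It is a smooth function that vanishes when $x'=x$ and also when $z=x$. So $|\Theta|\leq c_1d(x,x')\,d(x,z)$. Taking $(x,x')\in S$ and $z=h(x)=h(x')$ gives
\begin{equation}\label{e2}
\|e+\Delta v\|\leq c_1\|v\|\rho.
\end{equation}

By step (1), the sums that define $Jw(x)$ and $Jw(x')$ on $M$, and the sum that defines $J\Delta w(s)$ on $S$, are all indexed by the triples $(k,j,t)$ with $t=(y,y')\in S$ and $\sigma^j(t)=\sigma^k(s)$. Subtracting, we find
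$$
\Delta v(s)-J\Delta w(s)=\sum_{k,j,t}\big[\Pi_sA_{kj}(x',y')-A_{kj}(x,y)\Pi_t\big]\,w(y').
$$
Each bracket is a smooth function of $(x,x',y,y')$ that vanishes when $x'=x$ and $y'=y$. Both $s$ and $t$ lie in $S$, so $d(x,x')\leq\rho$ and $d(y,y')\leq\rho$. As the number of terms is bounded,
\begin{equation}\label{e3}
\|\Delta v-J\Delta w\|\leq c_2\|w\|\rho.
\end{equation}
From (\ref{semi}), (\ref{e2}) and (\ref{e3}) we get
\begin{equation}\label{e4}
\|e+J\Delta w\|\leq c_3\delta\rho.
\end{equation}

{\bf (4) Conclusion.} Apply Lemma \ref{inverse} on $S$, and then (\ref{e1}) and (\ref{e4}):
$$
\tfrac34\|\Delta w\|\leq\|(I-T)J\Delta w\|\leq\frac{\rho}{8K}+(1+\kappa)c_3\delta\rho.
$$
Using (\ref{e4}) once more,
$$
\rho=\|e\|\leq K\|\Delta w\|+c_3\delta\rho\leq\big(\tfrac16+c_4\delta\big)\rho.
$$
If $c_4\delta<5/6$, then $\rho=0$.
\end{proof}

By invariance of domain, the image of the continuous injective map $h$ is open. It is also closed, so $h$ is a homeomorphism of $M$. Together with (\ref{semi}), this gives condition (5) with $C=2\kappa K$ and completes the proof of Proposition \ref{psuf}.

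\subsection{Proofs of the theorems.}

\begin{proof}[Proof of Theorem \ref{main}]
The implication $(1)\Rightarrow(2)$ was recalled in Section \ref{nec}. The implications $(2)\Rightarrow(3)$ and $(5)\Rightarrow(1)$ are immediate. By Proposition \ref{pL}, each of (3) and (4) implies that $f$ is a covering satisfying Condition (L). By Proposition \ref{psuf}, this implies both (4) and (5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
The map $g$ of Proposition \ref{pex} is $C^1$ stable by Proposition \ref{psuf}.
\end{proof}

\section{More examples and answers to two questions.}\label{more}
Question 2 of \cite{ipr} asks whether there is a $C^1$ stable map in each homotopy class. Stable maps have no critical points, and Theorem \ref{dense} shows that this is the only obstruction.

\begin{cor}\label{class}
A homotopy class of self maps of $M$ contains a $C^1$ stable map if and only if it contains a map without critical points. In particular, every integer $m\times m$ matrix with nonzero determinant is the action on the first homology of some $C^1$ stable map of the torus $\T^m$.
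\end{cor}

Question 1 of \cite{ipr} asks whether the stable maps of $\T^2$ always have an expanding factor, as Przytycki's example does. The answer is negative, even among noninvertible maps.

\begin{cor}
There is a $C^1$ stable map $g$ of $\T^2$, of degree two, with the following property. If $E$ is an expanding map of a closed connected manifold $M'$, and $H:\T^2\to M'$ is continuous and satisfies $Hg=EH$, then $H$ is constant.
\end{cor}
\begin{proof}
The matrix $A=\left(\begin{smallmatrix}3&1\\1&1\end{smallmatrix}\right)$ has eigenvalues $2\pm\sqrt2$, and its contracting eigenline projects to a dense line in $\T^2$. Let $g$ be a stable map in the class of $A$, given by Corollary \ref{class}.

Choose lifts to the universal covers with $\tilde H\tilde g=\tilde E\tilde H$. In an adapted metric, $\tilde E$ is a diffeomorphism whose inverse is a contraction. The map $\tilde g-A$ is bounded and $\tilde H$ is uniformly continuous on $\R^2$, so $\tilde HA$ is at bounded distance from $\tilde E\tilde H$. Hence the maps $H_n=\tilde E^{-n}\tilde HA^n$ converge uniformly to a continuous map $H_\infty$ at bounded distance from $\tilde H$. If $A^n(x-y)\to0$, then $H_\infty(x)=H_\infty(y)$.

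For $k\in\Z^2$, let $\gamma_k$ be the deck transformation with $\tilde H(x+k)=\gamma_k\tilde H(x)$. The maps $\tilde E\gamma_k$ and $\gamma_{Ak}\tilde E$ are lifts of $E$ that agree on the image of $\tilde H$, so they are equal. It follows that $H_n(x+k)=\gamma_kH_n(x)$ for all $n$. Thus $H_\infty$ is a lift of a continuous map $\T^2\to M'$, which is constant on a dense line. So $H_\infty$ is constant and the image of $\tilde H$ is bounded. This image is forward invariant under $\tilde E$, which expands distances, and therefore it is a single point.
\end{proof}

\end{document}
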